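\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{$f$-Vectors and Betti Numbers of Polyhedral Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Bj\"orner and Kalai that regular cell complexes with the intersection property, and in particular polyhedral complexes, have the same pairs of $f$-vectors and Betti numbers as simplicial complexes.
The proof splits a complex at a vertex and compares the two pieces with Macaulay's bound.
It applies to every ranked meet-semilattice.
As consequences, the Whitney numbers of a Cohen-Macaulay lattice and the Betti numbers in the linear strand of any graded ideal are $f$-vectors of simplicial complexes.
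\end{abstract}

\section{Introduction}

The face numbers of a complex restrict its homology far more than the Euler-Poincar\'e formula indicates.
In this paper we find all of these restrictions for polyhedral complexes and, more generally, for regular cell complexes in which any two cells meet in a common face.

The Kruskal-Katona theorem characterizes the $f$-vectors of simplicial complexes, and it has been extended in two directions.
Wegner \cite{Wegner} showed that regular cell complexes with the intersection property have no additional $f$-vectors.
Bj\"orner and Kalai \cite{BK88} determined which $f$-vectors and Betti numbers occur together in a simplicial complex.
They conjectured that the two extensions can be combined, so that their characterization holds for all complexes with the intersection property \cite{BK89,BK91}.
Their proof uses algebraic shifting, which requires a face ring and is not available for cell complexes.
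To our knowledge the conjecture has remained open, even for polyhedral complexes.

We prove the conjecture over every field.
The strategy resembles one in Kolins's work on triangulated balls \cite{Kolins} (see \cite{GMN} for recent progress on that problem).
To rule out a vector, Kolins assumes that a ball realizes it, splits the ball, and shows that the pieces cannot all satisfy Macaulay's inequalities.
We argue similarly with the rank of a boundary map, splitting at a vertex.
Although no order ideal of monomials is present, the bound that survives the splitting is Macaulay's.
Induction on the link and the deletion of a vertex is also the method behind Wegner's theorem and the generalized Macaulay theorems of \cite{BFS,Nevo}.
Those results count faces, whereas we bound ranks.

The argument never uses that the boundary of a cell is a sphere.
It therefore proves a statement about arbitrary ranked meet-semilattices that is stronger than the conjecture.
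In the last part of the paper we apply this statement to Cohen-Macaulay lattices and to the linear syzygies of graded ideals, monomial or not.

Section \ref{S:Background} fixes notation, and section \ref{S:Known} states the known results and the conjecture.
Section \ref{S:Split} contains the splitting argument.
Section \ref{S:Const} gives the matching construction and completes the proof of the conjecture.
Section \ref{S:Cons} treats the extremal complexes and the two applications.

\section{Notation and Background}\label{S:Background}

Fix a field $\kk$.
All complexes and posets are finite, and all homology is reduced with coefficients in $\kk$.

A CW complex $X$ is a \emph{regular cell complex} if each characteristic map is a homeomorphism onto a closed cell.
It has the \emph{intersection property} if the intersection of any two closed cells is empty or a closed cell.
Polyhedral complexes and simplicial complexes are examples.
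We write $f_k$ for the number of $k$-cells and $\beta_k=\dim \tilde H_k(X)$.

A \emph{ranked meet-semilattice} is a poset $L$ in which any two elements have a meet $x\wedge y$, together with a function $\rho$ that is zero on the least element $\hat 0$ and increases by one along each cover relation.
The elements of rank one are the \emph{atoms}.
For an atom $a$, the set $L_{\geq a}$ is again a ranked meet-semilattice, with least element $a$ and rank function $\rho-1$.
We will use the following observation:
\begin{equation}\label{E:meet}
\text{if $x \neq x'$ both cover $y$, then $x\wedge x'=y$.}
\end{equation}

If $X$ is a regular cell complex with the intersection property, then its cells, together with the empty cell $\hat 0$, form a ranked meet-semilattice $L(X)$ with $\rho=\dim+1$.
The order complex of $L(X)\setminus\{\hat0\}$ is the barycentric subdivision of $X$, and the open interval $(\hat 0,x)$ triangulates the boundary of the cell $x$ \cite{Bjorner84}.
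A cell of positive dimension is the join of any two of its facets.
By induction every cell is the join of its vertices, and so is determined by them.

Given positive integers $n$ and $r$, write
$$n=\binom{n_r}{r}+\binom{n_{r-1}}{r-1}+\cdots+\binom{n_j}{j}, \qquad n_r>\cdots>n_j\geq j\geq 1,$$
and define
$$\kappa_r(n)=\sum_{i=j}^r\binom{n_i}{i-1}, \qquad \varphi_r(n)=\sum_{i=j}^r\binom{n_i-1}{i-1}.$$
Put $\kappa_r(0)=\varphi_r(0)=0$.
Note that $\varphi_1(n)=1$ for $n \geq 1$, and that $\varphi_r\bigl(\binom mr\bigr)=\binom{m-1}{r-1}$.

Order the $r$-subsets of $\{1,2,\ldots\}$ in \emph{rev-lex order}: $S$ precedes $T$ if the largest element of their symmetric difference lies in $T$.
The first $n$ sets are those of the form $S\cup\{n_{i+1}+1,\ldots,n_r+1\}$, where $j\le i\le r$ and $S$ is an $i$-subset of $\{1,\ldots,n_i\}$.
Hence exactly $\varphi_r(n)$ of them contain $1$.

We transfer this order to the monomials of degree $r$ by the bijection
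$$x_{i_1}x_{i_2}\cdots x_{i_r}\mapsto\{i_1,i_2+1,\ldots,i_r+r-1\},\qquad i_1\leq\cdots\leq i_r.$$
Exactly $\varphi_r(n)$ of the first $n$ monomials are then divisible by $x_1$.
The \emph{shadow} $\Sh(M)$ of a set $M$ of monomials of degree $r$ is the set of their divisors of degree $r-1$.
Replacing a variable by $x_1$ never moves a monomial later in the order.
So if $M$ is the initial segment of size $n$, then
\begin{equation}\label{E:shadow}
\Sh(M)=\{u : x_1u\in M\},
\end{equation}
and this is the initial segment of size $\varphi_r(n)$ in degree $r-1$.

\begin{thm}[Macaulay \cite{Macaulay}]\label{T:Macaulay}
Every set $M$ of monomials of degree $r$ satisfies $|\Sh(M)|\geq\varphi_r(|M|)$.
\end{thm}

\section{Known and Conjectured Conditions on $f$-Vectors and Betti Numbers}\label{S:Known}

Let $f=(f_0,f_1,\ldots)$ and $\beta=(\beta_0,\beta_1,\ldots)$ be sequences of non-negative integers that are eventually zero.
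For $k\geq0$ define
$$\chi_{k-1}=\sum_{j\geq k}(-1)^{j-k}(f_j-\beta_j).$$
Suppose that $f$ and $\beta$ belong to a non-empty cell complex, and let $\partial_k$ be the boundary map on $k$-chains in its augmented chain complex.
Then $f_j-\beta_j=\operatorname{rank}\partial_j+\operatorname{rank}\partial_{j+1}$, so
\begin{equation}\label{E:chi}
\chi_{k-1}=\operatorname{rank}\partial_k .
\end{equation}
In particular $\chi_{-1}=1$ and every $\chi_k$ is non-negative.
Simplicial complexes satisfy non-linear conditions as well.

\begin{thm}[Bj\"orner and Kalai \cite{BK88}]\label{T:BK}
The sequences $f$ and $\beta$ belong to a non-empty simplicial complex if and only if $\chi_{-1}=1$ and, for all $k\geq1$, we have $\chi_k\geq0$ and $\kappa_{k+1}(\chi_k+\beta_k)\leq\chi_{k-1}$.
\end{thm}

Wegner's theorem \cite{Wegner} says that a regular cell complex with the intersection property satisfies $\kappa_{k+1}(f_k)\leq f_{k-1}$.
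The following statement is a common extension of the two results.

\begin{conj}[Bj\"orner and Kalai \cite{BK89,BK91}]\label{C:BK}
Theorem \ref{T:BK} remains true for regular cell complexes with the intersection property.
\end{conj}

For example, the vector $f=(8,12,10)$ satisfies Wegner's inequalities, and together with $\beta=(0,0,5)$ it satisfies the linear conditions.
Conjecture \ref{C:BK} predicts that no connected polyhedral complex has this $f$-vector.
The intersection property cannot be dropped, since any number of $2$-cells may be attached along one triangle.

\section{A Lower Bound on the Rank of the Boundary Map}\label{S:Split}

By (\ref{E:chi}), the conjecture is a lower bound on the rank of $\partial_k$ in terms of the number of $k$-cells.
The link of a vertex in a regular cell complex need not be a regular cell complex.
We therefore work with semilattices, where links cause no difficulty.

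\subsection{The Whitney Complex}\label{S:Whitney}

The complex defined here is the top-degree part of Whitney homology \cite{Baclawski,Bjorner82}.

Let $L$ be a ranked meet-semilattice.
An \emph{$r$-flag} is a chain $(x_1,\ldots,x_r)$ with $\rho(x_i)=i$.
We set $x_0=\hat0$, and there is a single empty $0$-flag.
Let $W_r=W_r(L)$ be the space of $\kk$-linear combinations of $r$-flags that satisfy, for each $1\leq i<r$, the following condition:
\begin{quote}
$(C_i)$ \ If all entries other than $x_i$ are fixed and $x_i$ varies, the coefficients of the resulting flags sum to zero.
\end{quote}
These conditions do not mix flags with different top elements.
Hence $W_r=\bigoplus_{\rho(x)=r}W_x$, where $W_x$ consists of the combinations of flags ending in $x$.
For $r\geq1$, deleting $x$ identifies $W_x$ with the space of top-dimensional cycles of the order complex of $(\hat0,x)$, so that
$$W_x\cong\tilde H_{r-2}\bigl((\hat0,x)\bigr).$$
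A subspace $U\subseteq W_r$ is \emph{homogeneous} if $U=\bigoplus_x (U\cap W_x)$.

Let $\partial$ be the linear map that deletes the last entry of a flag.
It preserves the conditions $(C_i)$ for $i<r-1$, so it maps $W_r$ to $W_{r-1}$.
Condition $(C_{r-1})$ gives $\partial^2=0$.

To interpret this complex, let $K_r$ be the order complex of $\{x:1\leq\rho(x)\leq r\}$.
Then $W_r=H_{r-1}(K_r,K_{r-1})$, and $\partial$ is the connecting homomorphism up to sign.
If $L=L(X)$, then $K_r$ subdivides the $(r-1)$-skeleton of $X$.
In this case $(W,\partial)$ is the augmented cellular chain complex of $X$, up to signs, with the $k$-cells in degree $k+1$.
Each $W_x$ is one-dimensional, and its generator involves every flag that ends in $x$.

\subsection{Splitting at an Atom}

Fix an atom $a$.
We first show that the elements lying above $a$ support no cycle.

\begin{lemma}\label{L:star}
For $r \geq 1$, the map $\partial$ is injective on $\bigoplus_{x\geq a,\ \rho(x)=r}W_x$.
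\end{lemma}

\begin{proof}
Let $z$ be a non-zero element of this space.
For each flag occurring in $z$, consider the first index $i$ with $x_i\geq a$.
Choose a flag $(x_1,\ldots,x_r)$ occurring in $z$ for which $i$ is as large as possible.

Suppose that $i<r$.
By $(C_i)$, another flag occurring in $z$ differs from this one only in position $i$, where it has an entry $x_i'$.
The choice of $i$ forces $x_i'\geq a$.
Now (\ref{E:meet}) gives $x_{i-1}=x_i\wedge x_i'\geq a$, a contradiction.
Hence $i=r$, which means that $x_{r-1}\not\geq a$.

By (\ref{E:meet}) again, $x_r$ is the only element above $a$ that covers $x_{r-1}$.
So the coefficient of $(x_1,\ldots,x_{r-1})$ in $\partial z$ equals the coefficient of $(x_1,\ldots,x_r)$ in $z$, which is non-zero.
\end{proof}

Next define a linear map $\lambda$ from combinations of flags of $L$ to combinations of flags of $L_{\geq a}$ by
$$\lambda(x_1,x_2,\ldots,x_r)=\begin{cases}(x_2,\ldots,x_r)&\text{if }x_1=a,\\ 0&\text{otherwise.}\end{cases}$$
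The conditions $(C_2),\ldots,(C_{r-1})$ on the flags that begin with $a$ are exactly the conditions defining $W_{r-1}(L_{\geq a})$.
Thus $\lambda$ maps $W_x(L)$ into $W_x(L_{\geq a})$ when $x\geq a$, and it kills $W_x(L)$ otherwise.
For $r\geq2$ we have $\lambda\partial=\partial\lambda$ on $W_r(L)$.

Given a homogeneous subspace $U\subseteq W_r(L)$, put
$$U'=U\cap\ker\lambda\subseteq W_r(L), \qquad U''=\lambda(U)\subseteq W_{r-1}(L_{\geq a}).$$
Both are homogeneous, and $\dim U=\dim U'+\dim U''$.
When $U$ is spanned by a family of cells, $U'$ is spanned by the cells that avoid the vertex $a$, and $U''$ has a basis indexed by those that contain it.

\begin{lemma}\label{L:split}
If $r\geq2$, then
$$\dim\partial U\geq\dim U''\qquad\text{and}\qquad\dim\partial U\geq\dim\partial U'+\dim\partial U''.$$
\end{lemma}

\begin{proof}
The space $\bigoplus_{x\geq a}(U\cap W_x)$ maps onto $U''$ under $\lambda$, and it maps injectively into $\partial U$ by Lemma \ref{L:star}.
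This proves the first inequality.
For the second, $\lambda$ maps $\partial U$ onto $\partial U''$, and its kernel contains $\partial U'$.
\end{proof}

\subsection{Comparing the Pieces}

The two bounds of Lemma \ref{L:split} match a recursive inequality for Macaulay's function.
Inequalities of this kind are used in \cite{BFS,Nevo}.
We include a proof of the form that we need.

\begin{lemma}\label{L:numerical}
For $r\geq2$ and $p,q\geq0$,
$$\varphi_r(p+q)\leq\max\{\,q,\ \varphi_r(p)+\varphi_{r-1}(q)\,\}.$$
\end{lemma}

\begin{proof}
Let $A$ consist of the first $p$ monomials of degree $r$ in $x_2,x_3,\ldots$, and let $B$ consist of the first $q$ monomials of degree $r-1$ in $x_1,x_2,\ldots$.
The set $M=A\cup x_1B$ has $p+q$ elements, and
$$\Sh(M)=\Sh(A)\cup B\cup x_1\Sh(B).$$
By (\ref{E:shadow}), $x_1\Sh(B)$ is the set of multiples of $x_1$ in $B$, and it has $\varphi_{r-1}(q)$ elements.
The rest of $B$ and the set $\Sh(A)$ are both initial segments of the monomials of degree $r-1$ in $x_2,x_3,\ldots$, so one contains the other.
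Therefore
$$|\Sh(M)|=\varphi_{r-1}(q)+\max\{q-\varphi_{r-1}(q),\ \varphi_r(p)\}.$$
Now apply Theorem \ref{T:Macaulay}.
\end{proof}

\begin{thm}\label{T:rank}
Let $L$ be a ranked meet-semilattice, let $r\geq1$, and let $U$ be a homogeneous subspace of $W_r(L)$.
Then
$$\dim\partial U\geq\varphi_r(\dim U).$$
\end{thm}

\begin{proof}
Suppose not.
Among all counterexamples, in all semilattices, choose one with $r$ minimal and then with $\dim U$ minimal.
Clearly $U\neq0$.
If $r=1$, then $U$ contains an atom, whose boundary is the empty flag, and the bound holds.
So $r\geq2$.

Let $a$ be the first entry of a flag that occurs in some element of $U$, and split $U$ at $a$.
Put $p=\dim U'$ and $q=\dim U''$.
By the choice of $a$ we have $q>0$, so neither $U'$ nor $U''$ is a counterexample.
Lemmas \ref{L:split} and \ref{L:numerical} give
$$\dim\partial U\geq\max\{q,\ \varphi_r(p)+\varphi_{r-1}(q)\}\geq\varphi_r(p+q),$$
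a contradiction.
\end{proof}

\section{Construction and Characterization}\label{S:Const}

In this section we show that any numbers allowed by Theorem \ref{T:rank} come from a simplicial complex.
The complex is the near-cone of Bj\"orner and Kalai \cite{BK88}.
We give the argument because our hypothesis is stated in terms of $\varphi_r$.

\begin{lemma}\label{L:const}
Let $w_r$ and $b_r$, for $r\geq1$, be non-negative integers that are eventually zero.
Suppose that $b_1\leq1$ and that
$$\varphi_r(w_r)\leq b_r \qquad\text{and}\qquad b_r+b_{r+1}\leq w_r\qquad\text{for all } r \geq 1.$$
Then there is a simplicial complex with $w_r$ faces of cardinality $r$, whose boundary map on these faces has rank $b_r$ over every field.
If $b_1=1$ and $b_r+b_{r+1}=w_r$ for all $r$, the complex can be taken to be a cone.
\end{lemma}

\begin{proof}
Among the $r$-subsets of $\{2,3,\ldots\}$, let $\Z_r$ consist of the first $w_r-b_r$ and let $\B_r$ consist of the first $b_{r+1}$.
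For $r=0$ we take $\Z_0=\{\emptyset\}$, and $\B_0$ is defined because $b_1\leq1$.
By hypothesis $\B_r\subseteq\Z_r$.

We claim that every $(r-1)$-subset $T$ of a set $S\in\Z_r$ lies in $\B_{r-1}$.
Let $\F$ consist of the first $w_r$ $r$-subsets of $\{1,2,\ldots\}$.
The members of $\F$ that avoid $1$ form an initial segment of the $r$-subsets of $\{2,3,\ldots\}$, of size $w_r-\varphi_r(w_r)\geq w_r-b_r$.
Hence $S\in\F$.
Since $T\cup\{1\}$ precedes $S$, it also lies in $\F$.
Deleting $1$ from the members of $\F$ that contain it gives an initial segment of the $(r-1)$-subsets of $\{2,3,\ldots\}$, of size $\varphi_r(w_r)\leq b_r$.
So $T\in\B_{r-1}$, as claimed.

It follows that
$$\Delta=\bigcup_r\Z_r\ \cup\ \bigcup_r\{T\cup\{1\}:T\in\B_r\}$$
is closed under taking subsets.
It has $(w_r-b_r)+b_r=w_r$ faces of cardinality $r$.
The boundaries of the $b_r$ such faces that contain $1$ are linearly independent, since $T$ occurs only in the boundary of $T\cup\{1\}$.
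For $S\in\Z_r$, the identity $\partial\partial(S\cup\{1\})=0$ expresses $\partial S$ through the boundaries of the faces $T\cup\{1\}$ with $T\subset S$, and these faces lie in $\Delta$.
So the rank is $b_r$.

Under the last hypothesis of the lemma, $\B_r=\Z_r$ for all $r$, and $\Delta$ is a cone with apex $1$.
\end{proof}

We can now prove Conjecture \ref{C:BK}.

\begin{thm}\label{T:main}
Let $f$ and $\beta$ be sequences of non-negative integers that are eventually zero, and let $\kk$ be any field.
The following are equivalent.
\begin{enumerate}
\item $f$ and $\beta$ are the $f$-vector and the Betti numbers over $\kk$ of a non-empty regular cell complex with the intersection property.
\item They are those of a non-empty polyhedral complex.
\item They are those of a non-empty simplicial complex.
\item $\chi_{-1}=1$, and $\chi_{k-1}\geq\varphi_{k+1}(f_k)$ for all $k\geq1$.
\end{enumerate}
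\end{thm}

\begin{proof}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear.

Assume $(1)$, and let $X$ be the complex.
Apply Theorem \ref{T:rank} to $U=W_{k+1}(L(X))$, which has dimension $f_k$.
By (\ref{E:chi}) this gives $(4)$.

Assume $(4)$, and put $w_r=f_{r-1}$ and $b_r=\chi_{r-2}$.
Then $b_1=1\geq\varphi_1(w_1)$, and $b_r\geq\varphi_r(w_r)\geq0$ for $r\geq2$.
Also $b_r+b_{r+1}=f_{r-1}-\beta_{r-1}\leq w_r$.
The complex given by Lemma \ref{L:const} has $f$-vector $f$, and its Betti number in dimension $r-1$ is $w_r-b_r-b_{r+1}=\beta_{r-1}$.
This is $(3)$.
\end{proof}

In the example of section \ref{S:Known}, ten $2$-cells have boundaries spanning a space of dimension at least $\varphi_3(10)=6$.
A connected graph with $8$ vertices and $12$ edges has a cycle space of dimension $5$, so no such complex exists.

\section{Consequences of the Rank Bound}\label{S:Cons}

\subsection{Extremal Complexes}

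When the number of $k$-cells is a binomial coefficient, equality in Theorem \ref{T:rank} forces the cells to be simplices.
To see this we need a strict form of Lemma \ref{L:numerical}.

\begin{lemma}\label{L:strict}
If $r\geq2$ and $0<q<\binom{m-1}{r-1}$, then
$$\varphi_r\left(\binom mr-q\right)+\varphi_{r-1}(q)>\binom{m-1}{r-1}.$$
\end{lemma}

\begin{proof}
Let $\mathcal S$ and $\mathcal T$ consist of the first $q$ and the last $q$ of the $(r-1)$-subsets of $\{1,\ldots,m-1\}$.
Let $s_j$ and $t_j$ count the members of $\mathcal S$ and $\mathcal T$ that contain $j$.
The last $q$ $r$-subsets of $\{1,\ldots,m\}$ are the sets $T\cup\{m\}$ with $T\in\mathcal T$.
So the left side of the inequality equals $\binom{m-1}{r-1}-t_1+s_1$.

Replacing $j$ by $1$ moves a set earlier, so $s_1\geq s_j$ and $t_1\leq t_j$ for all $j$.
The $s_j$ and the $t_j$ have the same average.
Hence $s_1\geq t_1$, and equality would force all the $s_j$ to be equal.
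In that case $\mathcal S$ would be invariant under every transposition $(1\ j)$, and so would contain all of the $(r-1)$-subsets.
This contradicts the assumption on $q$.
\end{proof}

\begin{thm}\label{T:extremal}
Let $k\geq1$ and $m\geq k+2$, and let $X$ be a regular cell complex with the intersection property and $f_k=\binom m{k+1}$.
Then $\beta_k\leq\binom{m-1}{k+1}$.
If equality holds, the $k$-cells and their faces form the $k$-skeleton of a simplex with $m$ vertices.
\end{thm}

\begin{proof}
Put $r=k+1$.
The inequality follows from Theorem \ref{T:rank}.
Call a family $\F$ of $k$-cells \emph{tight of order $m$} if it has $\binom mr$ members and their boundaries span a space of dimension $\binom{m-1}{r-1}$.
If equality holds, the family of all $k$-cells is tight.
We prove by induction on $m\geq r+1$ that a tight family generates the $k$-skeleton of a simplex with $m$ vertices.

Let $a$ be a vertex of a cell of $\F$, lying in $q$ cells of $\F$, and split the span of $\F$ at $a$.
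The first inequality of Lemma \ref{L:split} gives $q\leq\binom{m-1}{r-1}$.
The second, together with Theorem \ref{T:rank} and Lemma \ref{L:strict}, rules out $q<\binom{m-1}{r-1}$.
So every vertex lies in exactly $\binom{m-1}{r-1}$ cells of $\F$.
Moreover, the boundaries of the $\binom{m-1}{r}$ cells avoiding $a$ span a space of dimension at most
$$\binom{m-1}{r-1}-\binom{m-2}{r-2}=\binom{m-2}{r-1}.$$
By Theorem \ref{T:rank} these cells form a tight family of order $m-1$.
Note also that each cell of $\F$ misses some vertex, since no $k$-cell contains all the vertices of another.

Suppose first that $m=r+1$.
Then each vertex misses exactly one of the cells $F_1,\ldots,F_{r+1}$, and each $F_j$ is missed by some vertex $a_j$.
Intersecting any $r$ of the cells one at a time therefore gives a strictly decreasing chain of non-empty cells.
The chain starts in dimension $r-1$, so it ends in a single vertex.
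Hence $a_1,\ldots,a_{r+1}$ are the only vertices, and every non-empty proper subset of them is the vertex set of an intersection of the $F_j$.
Thus $\F$ generates the boundary of a simplex.

If $m>r+1$, each cell of $\F$ lies in a tight family of order $m-1$, and so is a simplex by induction.
Counting incidences shows that the number $n$ of vertices satisfies $n\binom{m-1}{r-1}=r\binom mr$, so $n=m$.
Distinct cells have distinct vertex sets, so every $r$-subset of the vertices occurs.
\end{proof}

\subsection{Cohen-Macaulay Lattices}

For a ranked meet-semilattice $L$ with M\"obius function $\mu$, let
$$w_r(L)=\sum_{\rho(x)=r}|\mu(\hat0,x)|.$$
When $L$ is a geometric lattice, these Whitney numbers count the faces of the broken circuit complex, which is a cone \cite{Brylawski}.
The numerical content of that result holds much more generally.

\begin{cor}\label{C:CM}
Let $L\neq\{\hat0\}$ be a ranked meet-semilattice in which each open interval $(\hat0,x)$ has homology only in degree $\rho(x)-2$.
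Then there is a simplicial complex with $f$-vector $(w_1(L),w_2(L),\ldots)$ and the same Betti numbers as the order complex of $L\setminus\{\hat0\}$.
In particular, the Whitney numbers of a Cohen-Macaulay lattice are the face numbers of a simplicial cone.
\end{cor}

\begin{proof}
By the hypothesis, $\dim W_x=|\mu(\hat0,x)|$, and the pair $(K_r,K_{r-1})$ of section \ref{S:Whitney} has homology only in degree $r-1$.
As with cellular homology, it follows that $(W,\partial)$ computes the homology of the order complex of $L\setminus\{\hat0\}$.
Apply Theorem \ref{T:rank} and Lemma \ref{L:const} with $b_r=\dim\partial W_r$.
If $L$ has a greatest element, the order complex is contractible.
Then $b_r+b_{r+1}=w_r(L)$ for all $r$, and the lemma gives a cone.
\end{proof}

\subsection{The Linear Strand of an Ideal}

Let $I$ be a non-zero proper graded ideal of $R=\kk[x_1,\ldots,x_n]$, and let $d$ be the least degree of a non-zero element of $I$.
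The Betti numbers in the \emph{linear strand} of $I$ are
$$\ell_r(I)=\dim\operatorname{Tor}^R_{r-1}(I,\kk)_{d+r-1},\qquad r\geq1.$$
For the face ideal of a ball with a missing edge, the Betti number that Kolins uses to detect a splitting is one of these \cite[section 4.1]{Kolins}.

If $\ell_p(I)\neq0$, then $\ell_r(I)\geq\binom pr$.
This is a case of a conjecture of Herzog, and it follows from work of Green \cite{Green}; see \cite{Romer}.
Hibi, Kimura and Murai \cite{HKM} showed that the Betti numbers form an $f$-vector for several classes of ideals, including those with a linear resolution.
The next theorem contains both the binomial bound and the case of a linear resolution.

\begin{thm}\label{T:strand}
For every non-zero proper graded ideal $I$, the sequence $(\ell_1(I),\ell_2(I),\ldots)$ is the $f$-vector of a simplicial complex.
\end{thm}

\begin{proof}
Extending the field does not change Betti numbers, so assume that $\kk$ is infinite.

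Let $T_1=R_d$.
For $r\geq2$, let $T_r$ be the space of arrays $z=(z_{i_1\cdots i_{r-1}})$ of forms of degree $d$ that are alternating in the indices and satisfy
\begin{equation}\label{E:Koszul}
\sum_i x_i\,z_{i\,i_2\cdots i_{r-1}}=0.
\end{equation}
Let $T_r(I)$ be the subspace of arrays with entries in $I_d$.
Since $I_{d-1}=0$, computing Tor with the Koszul complex gives $\dim T_r(I)=\ell_r(I)$.

Put $T_0=T_0(I)=\kk$.
For $p\in\kk^n$ define $\partial_p:T_r\to T_{r-1}$ by
$$(\partial_pz)_{i_1\cdots i_{r-2}}=\sum_ip_i\,z_{i_1\cdots i_{r-2}\,i}$$
when $r\geq2$, and by evaluation at $p$ when $r=1$.
Then $\partial_p^2=0$ and $\partial_pT_r(I)\subseteq T_{r-1}(I)$.
By Lemma \ref{L:const}, it is enough to find $p$ such that
\begin{equation}\label{E:goal}
\dim\partial_pT_r(I)\geq\varphi_r(\ell_r(I))\qquad\text{for all }r \geq 1.
\end{equation}

Give the monomial $u$ in position $(i_1,\ldots,i_{r-1})$ the multidegree $ux_{i_1}\cdots x_{i_{r-1}}$.
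This makes $T_r$ a multigraded space.
Let $L$ consist of $\hat0$ and the monomials of degrees $d,\ldots,d+n$, ordered by divisibility.
It is a ranked meet-semilattice with $\rho(u)=\deg u-d+1$.
For $z\in T_r$, let $\Psi(z)$ be the combination of flags in which
$$(u,\ ux_{i_1},\ ux_{i_1}x_{i_2},\ \ldots,\ ux_{i_1}\cdots x_{i_{r-1}})$$
has the same coefficient as $u$ has in $z_{i_1\cdots i_{r-1}}$.
Condition $(C_1)$ for $\Psi(z)$ is equation (\ref{E:Koszul}), and the remaining conditions hold because $z$ is alternating.
So $\Psi$ is an injective map from $T_r$ to $W_r(L)$.
It sends elements of multidegree $x$ into $W_x$, and $\Psi\partial_{\mathbf 1}=\partial\Psi$, where $\mathbf1=(1,\ldots,1)$.
Theorem \ref{T:rank} therefore gives
\begin{equation}\label{E:multi}
\dim\partial_{\mathbf1}U\geq\varphi_r(\dim U)\qquad\text{for every multigraded subspace }U\subseteq T_r.
\end{equation}

To pass to $T_r(I)$, choose integer weights $\omega_1,\ldots,\omega_n$ on the variables so that the monomials of $L$ have distinct weights.
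For $t\in\kk\setminus\{0\}$, let $\theta_t$ multiply each component of weight $c$ by $t^c$, and let it act as the identity on $T_0$.
With $p(t)=(t^{\omega_1},\ldots,t^{\omega_n})$ we have
$$\partial_{\mathbf1}\theta_t=\theta_t\partial_{p(t)}.$$
Choose a basis $z_j$ of $T_r(I)$ whose components $z_j^0$ of lowest weight are linearly independent, and let $c_j$ be the weight of $z_j^0$.
The $z_j^0$ span a multigraded subspace $U \subseteq T_r$ of dimension $\ell_r(I)$.
The vector $t^{-c_j}\theta_tz_j$ is polynomial in $t$, with value $z_j^0$ at $t=0$.
A minor that is non-zero at $t=0$ is non-zero for all but finitely many $t$.
For such $t$,
$$\dim\partial_{p(t)}T_r(I)=\dim\partial_{\mathbf1}\theta_tT_r(I)\geq\dim\partial_{\mathbf1}U.$$
Only finitely many $T_r$ are non-zero, so one value of $t$ works for all $r$.
Together with (\ref{E:multi}) this proves (\ref{E:goal}).
\end{proof}

Theorem \ref{T:strand} does not extend to total Betti numbers.
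As observed in \cite{HKM}, the edge ideal of a hexagon has Betti numbers $(6,9,6,2)$, while two tetrahedra require at least seven triangles.

Finally, Theorem \ref{T:main} is a numerical statement.
For simplicial complexes, algebraic shifting also preserves the ranks of the maps on homology induced by inclusions.
We do not know whether every pair of complexes with the intersection property can be replaced by a simplicial pair with the same face numbers, the same Betti numbers, and the same relative Betti numbers.

\end{document}
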